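\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}

\title{Higher Teichm\"uller Spaces Beyond Positivity\\ from Hypergeometric Monodromy Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

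\maketitle

\begin{abstract}
We construct connected components of character varieties of cocompact Fuchsian groups that consist entirely of discrete and faithful representations, none of which is positive in the sense of Guichard--Wienhard.
The simplest is formed by the pairs $a,b\in\SL_n(\RR)$, for odd $n\ge5$, that have positive eigenvalues and for which $ab+ba$ has rank one.
It is a cell of dimension $2n-2$, made of projective Anosov representations.
For even $n$ the same condition gives components of relative character varieties in $\SL_n(\RR)$ and $\Sp_n(\RR)$.
We also give examples in every genus.
The representations are glued from deformations of a thin hypergeometric group, and one explicit ping pong table serves in all degrees.
\end{abstract}

\section{Introduction}

A ping pong table is the usual way to certify that some explicit matrices generate a discrete group.
Such a certificate tends to survive a small change of the matrices and to fail after a large one.
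Teichm\"uller space is the classical exception: however far one deforms a Fuchsian representation of a closed surface group inside $\mathrm{PSL}_2(\RR)$, it stays discrete and faithful.
Which other representations behave in this way?

A union of connected components of a character variety that consists of discrete and faithful representations is called a \emph{higher Teichm\"uller space}; see Wienhard's survey \cite{Wie}.
The first examples were Hitchin components \cite{Hit,Lab,FG} and spaces of maximal representations \cite{BIW}.
Guichard--Wienhard found a common source for them, $\Theta$-positivity \cite{GW}, which produces further examples \cite{GLW,BGLPW,BCGGO}.
For closed surfaces, positivity is conjectured to account for all higher Teichm\"uller spaces.
Hitchin components also exist for surfaces with boundary \cite{FG,LM} and for orbifolds \cite{CG,ALS}.
The non-Hitchin Anosov representations of triangle reflection groups in $\SL_3(\RR)$, by contrast, do not fill a component \cite{LLS}.

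Thin hypergeometric monodromy groups \cite{Sar} are discrete groups of a different kind.
Brav--Thomas found ping pong tables for seven of them in $\Sp_4$ \cite{BT}, Filip showed that these are log-Anosov \cite{Fil}, and Filip--Fougeron found an infinite family in $\Sp_4(\RR)$ \cite{FF}.
In degree six, Bajpai--Dona--Nitsche found many more tables by computer \cite{BDN}, and Riestenberg--Taha--Trettel--Wienhard settled the last three cases \cite{RTTW}.
All these groups contain a transvection, which rules out positivity.
They are also rigid, so that each looks like an isolated accident.

This note shows that hypergeometric groups are building blocks for new higher Teichm\"uller spaces.
Our main result, Theorem~\ref{thm:torus}, begins with the following statement.
\begin{quote}
\emph{If $a,b\in\SL_n(\RR)$ have positive eigenvalues and $ab+ba$ has rank one, then they generate a discrete group. It is free on $a,b$ when $n$ is even, and has the presentation $\langle a,b\mid[a,b]^2\rangle$ when $n$ is odd.}
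\end{quote}
For odd $n$, these pairs fill a whole component of the character variety of the cocompact Fuchsian group $\langle a,b\mid[a,b]^2\rangle$.
For even $n$, they fill a component of a relative character variety of the punctured torus.
When $n=2$ this is Teichm\"uller space, and when $n=3$ it is the space of convex projective structures \cite{CG}.
When $n\ge4$, no representation in the component is positive, and a generic one is Zariski dense.
Theorem~\ref{thm:genus} gives such components in every genus, and Theorem~\ref{thm:thin} gives thin integral points in every degree.

We know of no earlier positive-dimensional higher Teichm\"uller space of a Fuchsian group that does not come from positivity.
Our cocompact groups have torsion, so the conjecture for closed surfaces is not contradicted. What we show is that its analogue for cocompact Fuchsian groups is false.
We do not decide thinness for further hypergeometric groups with cyclotomic parameters.

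Several ingredients are classical.
Pairs of matrices whose commutator is a scalar multiple of a pseudo-reflection form the phase space of the Ruijsenaars--Schneider system, and their Cauchy normal form is its Lax matrix \cite{RS,FR}.
The matrices in our ping pong table are Liv\v{s}ic's triangular model of an operator whose real part has rank one \cite{Bro}.
Ping pong with simplicial cones goes back, for hypergeometric groups, to \cite{BT}.
Our closedness argument in higher genus is a collar lemma in the spirit of \cite{LZ}.

\paragraph{Use of AI.} This note was written by an AI model. None of the proofs depends on a machine computation.

\section{Hypergeometric groups with positive eigenvalues}

Throughout, $n\ge2$.
A matrix $T$ is a \emph{pseudo-reflection} if $T-I$ has rank one.
It is then a transvection if $\det T=1$, and a reflection if $\det T=-1$.

We call an element of $\PGL_n(\RR)$ \emph{loxodromic} if it is represented by a matrix with $n$ distinct positive eigenvalues, and we always take this matrix to have determinant one.
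The hyperplanes spanned by its eigenvectors cut $\PP(\RR^n)$ into open simplices, its \emph{eigen-simplices}, and it preserves each of them.
Suppose that the eigen-simplex $\sigma$ is spanned by eigenvectors $e_1,\dots,e_n$, listed by decreasing eigenvalue.
The \emph{opposite} simplex $\sigma^*$ is the one spanned by $e_1,-e_2,e_3,\dots$.
It is disjoint from $\sigma$, and reversing the order of the $e_i$ does not change it.

Fix $r_1>\dots>r_n>0$ with product one.
A \emph{hypergeometric pair} with spectrum $r$ is a pair of real matrices $A,B$, each with eigenvalues $r_1,\dots,r_n$, such that $A+B$ has rank one.
The matrices $A$ and $-B$ are then Levelt's generators \cite{BH} of the hypergeometric group attached to
\[
f(x)=\prod_i(x-r_i),\qquad g(x)=\prod_i(x+r_i).
\]
The third local monodromy is
\[
T=-AB^{-1}=I-(A+B)B^{-1}.
\]
It is a transvection for even $n$ and a reflection for odd $n$.

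Write $A+B=v\phi$, with $v$ a vector and $\phi$ a linear form.
We need Levelt's rigidity theorem in the following explicit form.

\begin{lemma}\label{lem:cauchy}
There are eigenbases $(e_i)$ of $A$ and $(f_j)$ of $B$ such that
\[
v=\sum_i e_i=\sum_j c_jf_j,\qquad f_j=\sum_i\frac{e_i}{r_i+r_j},\qquad \phi(f_j)=1,\qquad \phi(e_i)=c_i,
\]
where $c_j$ has the sign $(-1)^{j-1}$.
In particular, the pair is determined by $r$ up to conjugation, and only scalars commute with both $A$ and $B$.
Given $A$, every point $[v]$ of an eigen-simplex of $A$ arises from exactly one $B$.
\end{lemma}

\begin{proof}
If $Bf_j=r_jf_j$, then $(A+r_j)f_j=\phi(f_j)v$.
Since $A+r_j$ is invertible, we can scale $f_j$ so that $\phi(f_j)=1$, and then $f_j=(A+r_j)^{-1}v$.
These vectors span $\RR^n$, so $v$ has a nonzero component $e_i$ in each eigenline of $A$.

Put $\Phi=\bigl(1/(r_i+r_j)\bigr)_{i,j}$. Cauchy's determinant is
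\begin{equation}\label{eq:cauchy}
\det\Phi=\prod_i\frac1{2r_i}\prod_{i<j}\Bigl(\frac{r_i-r_j}{r_i+r_j}\Bigr)^2\ne0 .
\end{equation}
The coordinates of $v$ in the basis $(f_j)$, and the numbers $\phi(e_i)$, both solve $\Phi c=(1,\dots,1)^t$.
This system says that $1-\sum_jc_j/(x+r_j)=f(x)/g(x)$, so
\[
c_j=\prod_i(r_j+r_i)\Big/\prod_{i\ne j}(r_j-r_i),
\]
which has the stated sign.

A matrix commuting with $A$ and $B$ is diagonal in the basis $(e_i)$ and preserves $[v]$, so it is scalar.
Finally, given $A$ and $v$, the formulas define a basis $(f_j)$ and hence $B$, and $(A+B)f_j=v$ for all $j$.
\end{proof}

We write $\sigma_A$ and $\sigma_B$ for the eigen-simplices of $A$ and $B$ that contain $[v]$.
By the lemma, $\sigma_A$ is spanned by the $e_i$ and $\sigma_B^*$ is spanned by the $f_j$.

The pseudo-reflection $T$ is the obstruction to positivity.

\begin{lemma}\label{lem:notpositive}
Let $\Gamma$ be a lattice in $\mathrm{Isom}(\HH^2)$, and let $\rho\colon\Gamma\to\PGL_n(\RR)$ send some element $\tau$ to the class of a pseudo-reflection.
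If $2\le j\le n/2$, there is no equivariant map $x\mapsto(\xi^j(x)\subseteq\xi^{n-j}(x))$ from $\partial\HH^2$ to flags of dimensions $j$ and $n-j$ that sends distinct points to transverse flags.
\end{lemma}

\begin{proof}
Choose $x$ with $\tau x\ne x$.
The pseudo-reflection fixes a hyperplane pointwise, and this hyperplane contains a nonzero vector of $\xi^j(x)$.
That vector also lies in $\xi^j(\tau x)\subseteq\xi^{n-j}(\tau x)$.
\end{proof}

Positive maps are transverse, and the positive structures are classified in \cite{GW}.
For $\PGL_n(\RR)$ they involve full flags, for $\Sp_{2g}(\RR)$ they involve Lagrangians, and for $\SO(g,g+1)$ with $g\ge3$ they involve isotropic planes.
So a representation as in Lemma~\ref{lem:notpositive} is not positive in $\PGL_n(\RR)$ for $n\ge4$, in $\Sp_{2g}(\RR)$ for $g\ge2$, or in $\SO(g,g+1)$ for $g\ge3$.
If $\Gamma$ is cocompact, the same holds for its restriction to any surface subgroup of finite index.
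Indeed, positive representations of closed surface groups are Anosov \cite{GLW}, and the Anosov property passes to finite extensions \cite{GW12}.

\section{Hypergeometric pairs play ping pong}

Our proofs of discreteness use the following version of the Klein--Maskit combination theorem.
Let $\Gamma$ be a discrete group of isometries of $\HH^2$ preserving a nonempty, locally finite family of disjoint geodesics, the \emph{walls}.
The components of their complement are the \emph{pieces}.
We assume that the stabilizer of each wall is generated by a hyperbolic translation, and that each piece is bounded by at least three walls.

\begin{lemma}\label{lem:criterion}
Let $\rho\colon\Gamma\to\PGL_n(\RR)$ send the generator of each wall stabilizer to a loxodromic element.
Suppose that for each piece $P$ and each wall $\ell$ bounding it we are given, equivariantly, an eigen-simplex $\sigma(P,\ell)$ of that element, such that
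\begin{enumerate}
\item[(1)] $\overline{\sigma(P,\ell')^*}\subset\sigma(P,\ell)$ whenever $\ell\ne\ell'$ both bound $P$;
\item[(2)] $\sigma(P',\ell)=\sigma(P,\ell)^*$ whenever $P$ and $P'$ are the two pieces along $\ell$.
\end{enumerate}
Then $\rho$ is discrete and faithful.
\end{lemma}

\begin{proof}
All half-planes below are open and bounded by walls, and $H^c$ is the half-plane opposite to $H$.
If $H$ is bounded by $\ell$, put $\sigma(H)=\sigma(P,\ell)$, where $P\subset H$ is the piece along $\ell$.
Then $\sigma(H^c)=\sigma(H)^*$ by (2).
By (1) and (2),
\begin{equation}\label{eq:nested}
H'\subsetneq H\quad\Longrightarrow\quad\overline{\sigma(H')}\subset\sigma(H)
\end{equation}
when $H'$ is a maximal proper sub-half-plane of $H$. The general case follows by induction on the number of walls in between.
In particular, disjoint half-planes have disjoint simplices.

Fix $H$, bounded by $\ell$.
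Choose distinct maximal proper sub-half-planes $H_1,H_2$ of $H$ and $H_3,H_4$ of $H^c$.
Let $U$ be the set of $u\in\PGL_n(\RR)$ such that $u\sigma(H)$ meets both $\sigma(H_1)$ and $\sigma(H_2)$, and $u\sigma(H^c)$ meets both $\sigma(H_3)$ and $\sigma(H_4)$.
This is an open neighborhood of the identity.

Let $\gamma\ell\ne\ell$. By symmetry we may assume that $\gamma\ell\subset H$.
Then $\gamma H$ or $\gamma H^c$ lies in a maximal proper sub-half-plane of $H$.
In the first case $\gamma H$ is disjoint from $H_1$ or from $H_2$. In the second case $\gamma H^c$ is disjoint from $H_3$.
Either way, $\rho(\gamma)\notin U$.
So $\rho^{-1}(U)$ lies in the stabilizer of $\ell$, on which $\rho$ is discrete and faithful.
\end{proof}

We now describe the piece on which a hypergeometric pair lives.
By a \emph{special point} we mean a cusp if $n$ is even, and a cone point of order two if $n$ is odd.
The orbifold fundamental group of an annulus with one special point is
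\[
\Delta=\langle\alpha\rangle*\langle\tau\rangle,
\]
where $\tau$ has infinite order for even $n$ and order two for odd $n$.
The boundary curves are $\alpha$ and $\beta=\tau^{-1}\alpha$.
A hypergeometric pair defines $\rho\colon\Delta\to\PGL_n(\RR)$ by $\rho(\alpha)=A$ and $\rho(\beta)=B$, so that $\rho(\tau)=T$.

\begin{proposition}\label{prop:table}
There is a compact set $Y\subset\sigma_A$ such that each of the sets
\[
\rho(\gamma)\overline{\sigma_A^*}\quad(\gamma\in\Delta\setminus\langle\alpha\rangle),\qquad\qquad
\rho(\gamma)\overline{\sigma_B^*}\quad(\gamma\in\Delta)
\]
lies in $A^kY$ for some $k\in\ZZ$.
\end{proposition}

\begin{proof}
The table is easiest to describe in a basis in which $A$ and $B$ are triangular.
Let $\one=(1,\dots,1)^t$ and $J=\one\one^t$, and let $\epsilon$ be the vector with entries $\epsilon_i=(-1)^{n-i}$.
Put $E=\diag(\epsilon_i)$, $R=\diag(r_i)$ and
\[
M=\begin{pmatrix}1&2&\cdots&2\\0&1&\ddots&\vdots\\\vdots&\ddots&\ddots&2\\0&\cdots&0&1\end{pmatrix}.
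\]
We have $M=(I+N)(I-N)^{-1}$, where $N$ is the upper shift matrix, and $ENE=-N$. Hence $M^{-1}=EME$. Moreover,
\[
M+M^t=2J,\qquad M\epsilon=\one,\qquad \epsilon^tM=(-1)^{n-1}\one^t .
\]
By Lemma~\ref{lem:cauchy} we may take
\[
A=MR,\qquad B=M^tR,\qquad v=\one,\qquad\phi=2\,\one^tR .
\]
Then $T=-M(M^t)^{-1}=I-2\,\one\epsilon^t$.

Let $C\subset\PP(\RR^n)$ be the closed simplex of nonnegative vectors, and put $C^*=EC$.
Since $A$ and $EA^{-1}E=R^{-1}M$ are nonnegative, $AC\subseteq C$ and $A^{-1}C^*\subseteq C^*$.

\medskip\noindent\emph{The eigen-simplices.}
Let $L$ be lower triangular, with strictly decreasing diagonal and positive entries below it.
The equations $(L_{jj}-L_{ii})y_i=\sum_{l<i}L_{il}y_l$ show that $L$ has a $j$-th eigenvector with $y_i=0$ for $i<j$ and $y_i>0$ for $i\ge j$.
Likewise, an upper triangular matrix with strictly increasing diagonal and positive entries above it has a $j$-th eigenvector with $y_i>0$ for $i\le j$ and $y_i=0$ for $i>j$.

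Applied to $A^t$, this gives left eigenvectors $\lambda_j$ of $A$ that are nonnegative, with positive last entry.
They are positive on $\one$, so they define $\sigma_A$.
Applied to $R^{-1}M$, it gives nonnegative vectors $y_j$ such that $Ey_j$ is the $j$-th eigenvector of $A$.
The supports of $\lambda_j$ and $y_j$ meet only in position $j$, so $\lambda_j(Ey_j)$ has the sign $\epsilon_j$, and the $Ey_j$ span $\sigma_A^*$.
Applied to $B$, it gives nonnegative eigenvectors. The form $\phi$ is positive on them, so they are positive multiples of the $f_j$.
We conclude that
\begin{equation}\label{eq:simplices}
\{[y]\in C:y_n\ne0\}\subset\sigma_A,\qquad\overline{\sigma_A^*}\subseteq C^*,\qquad\overline{\sigma_B^*}\subseteq C .
\end{equation}

\noindent\emph{The table.}
Let $m$ range over the nonzero integers if $n$ is even, and let $m=1$ if $n$ is odd.
The nontrivial powers of $T$ are $T^m=I-2m\,\one\epsilon^t$.
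With $m'=(-1)^nm$, the identities above give
\begin{align*}
T^mE&=E-2mJ, & EA^{-1}T^mE&=R^{-1}(M-2mJ),\\
T^mA&=(M+2m'J)R, & EA^{-1}T^mA&=R^{-1}(E+2m'J)R .
\end{align*}
For a nonzero integer $l$, the matrices $E+2lJ$ and $M+2lJ$ are, up to sign, nonnegative with positive last row.
The only one with zero entries is $M-2J=-M^t$.
Now put
\[
Z=C^*\cup AC,\qquad Y=\overline{\textstyle\bigcup_mT^mZ}.
\]
The left column shows that $T^mZ\subseteq C$, and the right column shows that $T^mZ\subseteq AC^*$.
Thus $Y\subseteq C\cap AC^*$.
The last coordinate does not vanish on $T^mZ$, and for even $n$ these compact sets converge to $[\one]$ as $|m|\to\infty$.
So $Y\subset\sigma_A$ by \eqref{eq:simplices}.
For $k\ge1$ we have $A^kY\subseteq AC$, and for $k\le-1$ we have $A^kY\subseteq A^{k+1}C^*\subseteq C^*$.
Altogether,
\begin{equation}\label{eq:pingpong}
T^mZ\subseteq Y\quad\text{if }\tau^m\ne1,\qquad\qquad A^kY\subseteq Z\quad\text{if }k\ne0 .
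\end{equation}

\noindent\emph{Playing the game.}
Write $\gamma=\alpha^{k_0}\tau^{m_1}\alpha^{k_1}\cdots\tau^{m_p}\alpha^{k_p}$, with all $\tau^{m_i}\ne1$ and with $k_i\ne0$ for $0<i<p$.
If $\gamma\notin\langle\alpha\rangle$, then $p\ge1$.
The set $\overline{\sigma_A^*}$ is $A$-invariant and lies in $Z$, so \eqref{eq:pingpong} gives $\rho(\gamma)\overline{\sigma_A^*}\subseteq A^{k_0}Y$.

Next let $K=\overline{\sigma_B^*}$.
By \eqref{eq:simplices} we have $AK\subseteq Z$, and hence $K=BK=T^{-1}AK\subseteq Y$.
As $K$ is $B$-invariant, we may choose $\gamma$ in its coset $\gamma\langle\beta\rangle$ so that $p$ is minimal.
If $p=0$ or $k_p\ne0$, then \eqref{eq:pingpong} gives $\rho(\gamma)K\subseteq A^{k_0}Y$.
Otherwise $\tau^{m_p}\ne\tau$, because $\tau\beta=\alpha$ and $p$ is minimal.
Then $T^{m_p}K=T^{m_p-1}AK\subseteq Y$, and we continue as before.
\end{proof}

The four matrix identities remain valid for $R=I$.
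In that case $A$ and $-B$ generate the integral hypergeometric group with $f=(x-1)^n$ and $g=(x+1)^n$, which for $n=6$ is the thin group A-1 of \cite{BDN,RTTW}.
Our pairs are deformations of this group.

Let $P$ be the universal cover of the annulus with its special point, and let $\ell_\alpha,\ell_\beta$ be the axes of $\alpha,\beta$.
The walls bounding $P$ are their $\Delta$-translates. Put
\begin{equation}\label{eq:assign}
\sigma(P,\gamma\ell_\alpha)=\rho(\gamma)\sigma_A,\qquad\sigma(P,\gamma\ell_\beta)=\rho(\gamma)\sigma_B .
\end{equation}
Proposition~\ref{prop:table}, applied to both $(A,B)$ and $(B,A)$, shows that these simplices satisfy condition (1) of Lemma~\ref{lem:criterion}.
It also controls Zariski closures.

\begin{lemma}\label{lem:zariski}
Suppose that a group of real matrices of determinant $\pm1$ contains a hypergeometric pair.
Then the identity component $G^0$ of its Zariski closure is $\SL_n$, $\Sp_n$ or $\SO_n$.
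It is $\SL_n$ unless $r_ir_{n+1-i}=1$ for all $i$.
\end{lemma}

\begin{proof}
The group $G^0$ contains $A^k$ and $B^k$ for some $k\ge1$.
Since $B^k\overline{\sigma_A^*}\subset\sigma_A$, the matrix of $B^k$ in the eigenbasis of $A^k$ has no zero entry.
So $G^0$ is irreducible on $\CC^n$.
A connected irreducible subgroup of $\SL_n(\CC)$ that is normalized by a pseudo-reflection is one of the three listed groups \cite[Proposition 6.4]{BH}.
In the last two cases the spectrum of $A^k$ is invariant under inversion.
\end{proof}

\section{The torus with one special point has a new component}

The orbifold fundamental group of a torus with one special point is
\[
\Gamma_n=\langle\mathsf a,\mathsf b\rangle\quad(n\text{ even}),\qquad
\Gamma_n=\langle\mathsf a,\mathsf b\mid[\mathsf a,\mathsf b]^2\rangle\quad(n\text{ odd}).
\]
Put
\[
\cX_n=\{(a,b)\in\SL_n(\RR)^2:\rank(ab+ba)=1\}.
\]
The condition says that $-aba^{-1}b^{-1}$ is a pseudo-reflection, and its determinant is necessarily $(-1)^n$.
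So each pair in $\cX_n$ defines a representation of $\Gamma_n$.

For even $n$, the set $\cX_n$ is the relative representation variety in which the cusp is sent to minus a transvection.
For odd $n$, no boundary condition is being imposed.
The trace of the involution $\rho([\mathsf a,\mathsf b])$ is locally constant on $\Hom(\Gamma_n,\SL_n(\RR))$, and $\cX_n$ is the open and closed subset on which it equals $2-n$.

Let $\cT_n\subset\cX_n$ be the set of pairs for which all eigenvalues of $a$ and $b$ are real and positive.

\begin{theorem}\label{thm:torus}
Let $n\ge2$.
\begin{enumerate}
\item[(a)] The set $\cT_n$ is open and closed in $\cX_n$, and $\cT_n/\GL_n(\RR)$ is homeomorphic to $\RR^{2n-2}$.
\item[(b)] Every pair in $\cT_n$ defines a discrete and faithful representation of $\Gamma_n$. If $n\ge4$, it is not positive.
\item[(c)] If $n$ is odd, this representation is projective Anosov.
\item[(d)] The self-dual pairs form a subcell of dimension $2\lfloor n/2\rfloor$. Each is conjugate to a pair generating a Zariski dense subgroup of $\Sp_{2g}(\RR)$ if $n=2g$, or of $\SO(g,g+1)$ if $n=2g+1$. Every other pair generates a Zariski dense subgroup of $\SL_n(\RR)$.
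\end{enumerate}
\end{theorem}

Intersecting $\cT_n$ with $\Sp_{2g}(\RR)^2$ or $\SO(g,g+1)^2$ therefore gives higher Teichm\"uller spaces for these groups as well.
They are not positive for $g\ge2$ and $g\ge3$, respectively.

\begin{proof}
(a) The set $\cT_n$ is closed, because a limit of matrices with positive eigenvalues and determinant one has positive eigenvalues.
For the remaining claims we find a normal form.

Let $(a,b)\in\cT_n$ and write $ab+ba=v\psi$.
The spectra of $a$ and $-a$ are disjoint, so this linear equation for $b$ has the unique solution
\[
b=\int_0^\infty e^{-ta}\,v\psi\,e^{-ta}\,dt .
\]
Since $b$ is invertible, $v$ is a cyclic vector and $\psi$ is a cyclic covector for $a$.
The formula
\[
S\bigl(p(a)v,q(a)v\bigr)=\psi\bigl(p(a)q(a)v\bigr),\qquad p,q\in\RR[x],
\]
therefore defines a nondegenerate symmetric form.
The matrix $a$ is self-adjoint for $S$, and $\psi=S(v,\cdot)$. Hence
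\[
Q(y,y'):=S(by,y')=\int_0^\infty\psi(e^{-ta}y)\,\psi(e^{-ta}y')\,dt
\]
is symmetric and positive definite.
Now $S=Q(b^{-1}\cdot,\cdot)$, so $b^{-1}$ is self-adjoint for $Q$.
Its eigenvalues are positive, so $S$ is positive definite.

It follows that $a$ is diagonal in an $S$-orthonormal basis.
Its eigenvalues are distinct because it has a cyclic vector.
After changing the signs of basis vectors,
\begin{equation}\label{eq:normal}
a=\diag(r_1,\dots,r_n),\qquad b=\Bigl(\frac{v_iv_j}{r_i+r_j}\Bigr)_{i,j},\qquad r_1>\dots>r_n>0,\quad v_i>0 .
\end{equation}
Conversely, the matrices \eqref{eq:normal} are positive definite and their anticommutator has rank one.

By symmetry, $b$ also has distinct eigenvalues.
Having distinct positive eigenvalues is an open condition, so $\cT_n$ is open in $\cX_n$.
Finally, write
\[
b_{ii}=\kappa_ie^{t_i},\qquad\kappa_i=\prod_{j\ne i}\frac{r_i+r_j}{|r_i-r_j|}.
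\]
By \eqref{eq:cauchy}, $\det b=e^{t_1+\dots+t_n}$.
The numbers $r_i$ and $t_i$ are continuous conjugacy invariants of the pair, and they determine \eqref{eq:normal} continuously.
They are constrained only by the ordering of the $r_i$ and by $\prod r_i=1$ and $\sum t_i=0$.
So they identify the quotient with a cell of dimension $2n-2$.

\medskip
(b) Realize $\Gamma_n$ as a Fuchsian group, and take as walls the translates of the axis of $\mathsf a$.
Cutting the torus along this curve leaves an annulus with one special point.
So all pieces are translates of a piece $P$ whose stabilizer is $\Delta$, with $\alpha=\mathsf a$ and $\beta=\mathsf b\mathsf a\mathsf b^{-1}$.
The piece on the other side of $\ell_\beta=\mathsf b\ell_\alpha$ is $\mathsf bP$.

The matrices $A=a$ and $B=bab^{-1}$ form a hypergeometric pair, since $A+B=(ab+ba)b^{-1}$.
Extend \eqref{eq:assign} equivariantly to all pieces. Then condition (1) of Lemma~\ref{lem:criterion} holds.
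In the basis of \eqref{eq:normal}, the vector $e_i$ of Lemma~\ref{lem:cauchy} is $v_i$ times the $i$-th basis vector, and $be_j=v_j^2f_j$.
Hence
\[
\sigma(\mathsf bP,\ell_\beta)=b\,\sigma_A=\sigma_B^*=\sigma(P,\ell_\beta)^*,
\]
which is condition (2).
So the representation is discrete and faithful. Lemma~\ref{lem:notpositive} gives the last claim.

\medskip
(c) Let $\lambda_1\ge\lambda_2\ge\cdots$ denote the moduli of the eigenvalues.
By Kassel--Potrie \cite{KP}, a representation of a word hyperbolic group is projective Anosov as soon as $\log(\lambda_1/\lambda_2)$ is bounded below by a positive multiple of the stable word length.
Here the stable word length is comparable to the translation length in $\HH^2$.

Give each simplex $\sigma(H)$ its Hilbert metric, and let $H'$ be a maximal proper sub-half-plane of $H$.
By Proposition~\ref{prop:table}, the diameter of $\sigma(H')$ in $\sigma(H)$ is bounded independently of $H$ and $H'$, because $A$ acts isometrically on $\sigma_A$ and $B$ on $\sigma_B$.
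By Birkhoff's theorem \cite{Bir}, the inclusion $\sigma(H')\subset\sigma(H)$ is then $\theta$-Lipschitz for a fixed $\theta<1$.

Suppose that the axis of $\gamma$ crosses $p\ge1$ walls per period.
Then $\rho(\gamma)$ maps some $\overline{\sigma(H)}$ into $\sigma(H)$ and is $\theta^p$-Lipschitz there.
Its derivative at the Perron fixed point has spectral radius $\lambda_2/\lambda_1$, so $\lambda_2/\lambda_1\le\theta^p$.

Since $(b,a)\in\cT_n$, the same estimate holds for the translates of the axis of $\mathsf b$.
The two families of walls together cut $\HH^2$ into compact polygons, of diameter at most $D$ say.
An element of translation length $L$ therefore crosses at least $L/2D$ walls of one family per period.
This gives the required bound.

\medskip
(d) The contragredient of the pair \eqref{eq:normal} is $(a^{-1},b^{-1})$, which again lies in $\cT_n$.
Applying \eqref{eq:cauchy} to the principal minors of $b$ gives $(b^{-1})_{ii}=\kappa_ie^{-t_i}$.
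So duality acts by
\[
(r_i,t_i)\longmapsto(r_{n+1-i}^{-1},-t_{n+1-i}),
\]
and its fixed set is a cell of dimension $2\lfloor n/2\rfloor$.

A self-dual pair preserves a nondegenerate bilinear form.
By Lemma~\ref{lem:cauchy} the form is unique up to scale, so it is symmetric or skew.
For even $n$ it is skew, because orthogonal groups contain no transvection.
For odd $n$ it is symmetric, and it is split because of the eigenvalues of $a$.
Lemma~\ref{lem:zariski} gives the density.

Conversely, suppose that the group $G^0$ of that lemma is $\Sp_n$ or $\SO_n$.
Then $a$ and $b$ multiply its form by $n$-th roots of unity.
These are products of two eigenvalues, hence equal to one, and the pair is self-dual.
\end{proof}

The Nielsen moves $(a,b)\mapsto(b,a)$, $(a^{-1},b)$ and $(a,ab)$ preserve $\cX_n$.
They also preserve $\cT_n$, since a product of two positive definite matrices has positive eigenvalues.
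So the component does not depend on the choice of standard generators.

\section{There are new components in every genus}

We obtain larger examples by gluing hypergeometric pairs to Hitchin representations.
Let $\Sigma$ be a compact oriented hyperbolic surface of genus $h$ with geodesic boundary curves $d_1,\dots,d_k$, where $k\ge1$ and $2h+k\ge3$.
A representation $\pi_1\Sigma\to\PGL_n(\RR)$ is \emph{Hitchin} if it can be deformed to a conjugate of the $(n-1)$-st symmetric power of a Fuchsian one, through representations that send every $d_j$ to a loxodromic element.

Hitchin representations thus form an open and closed subset of the set of representations with loxodromic boundary.
We use two further facts from \cite{FG,LM}.
Their conjugacy classes form a cell of dimension $(2h-2+k)(n^2-1)$.
Moreover, the attracting flags at the endpoints of the boundary lifts form positive tuples when taken in cyclic order.

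\begin{lemma}\label{lem:hitchin}
For a Hitchin representation, the boundary lifts $\ell$ of the universal cover $\tilde\Sigma$ carry eigen-simplices $\sigma(\tilde\Sigma,\ell)$ that satisfy condition (1) of Lemma~\ref{lem:criterion}.
They are equivariant and depend continuously on the representation.
\end{lemma}

\begin{proof}
Let $F_0,F_\infty$ be the flags at the ends of $\ell$, and let $F_1,F_2$ be the flags at two further endpoints, in cyclic order.
Positivity means that there is an eigenbasis in which $F_0,F_\infty$ are the standard opposite flags and $F_1=u_1F_0$, $F_2=u_1u_2F_0$.
Here $u_1,u_2$ are totally positive lower unitriangular matrices.
The lines of $F_1$ and $F_2$ both lie in the simplex $\sigma$ spanned by this basis.
So the lines at all further endpoints lie in a single eigen-simplex, which we take as $\sigma(\tilde\Sigma,\ell)$.

Now let $F_1,F_2$ be the flags at the ends of $\ell'$.
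By Lusztig \cite[\S8]{Lus}, $u_2F_0=u^+F_\infty$ for a totally positive upper unitriangular matrix $u^+$.
The totally positive matrix $u=u_1u^+$ sends $(F_0,F_\infty)$ to $(F_1,F_2)$, so $u\sigma$ and $u\sigma^*$ are opposite eigen-simplices for $\ell'$.
The entries of $u$ are positive, and those of $u^{-1}$ have checkerboard signs.
Hence $u\overline\sigma\subset\sigma$ and $\overline{\sigma^*}\subset u\sigma^*$.
The second inclusion shows that $u\sigma^*$ contains the line of $F_0$, so $\sigma(\tilde\Sigma,\ell')=u\sigma^*$.
The first inclusion is then condition (1).
\end{proof}

The annulus with one special point has two involutions that exchange its boundary curves, a reflection and a half-turn.
We glue one of the two quotients to each boundary curve of $\Sigma$.
This gives the lattices
\begin{align*}
\Gamma^+&=\langle\pi_1\Sigma,s_1,\dots,s_k\mid s_j^2,\ \text{and $\tau_j^2$ if $n$ is odd}\rangle, & \tau_j&=d_js_jd_j^{-1}s_j,\\
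\Gamma^-&=\langle\pi_1\Sigma,s_1,\dots,s_k\mid s_j^2,\ (d_js_j)^4\rangle, & \tau_j&=(d_js_j)^2
\end{align*}
in $\mathrm{Isom}(\HH^2)$.
The orbifold of $\Gamma^+$ has $k$ mirror boundary components.
Each has one corner, which is right-angled for odd $n$ and ideal for even $n$.
We use $\Gamma^-$ only for odd $n$.
It is the cocompact Fuchsian group of genus $h$ with $k$ cone points of order two and $k$ of order four.

In both groups, $\alpha=d_j$ and $\beta=s_jd_j^{\pm1}s_j$ generate a copy of $\Delta$ with $\tau=\tau_j$.
It has index two in $\langle d_j,s_j\rangle$.
Here and below, the sign is that of $\Gamma^\pm$.

Put $\cX^+=\Hom(\Gamma^+,\PGL_n(\RR))$ for odd $n$.
For even $n$, let $\cX^+$ consist of the representations that send each $\tau_j$ to the class of a transvection.
For $n=2g+1$, put $\cX^-=\Hom(\Gamma^-,\SO(g,g+1))$.

\begin{theorem}\label{thm:genus}
There are nonempty open and closed subsets $\cT^\pm\subset\cX^\pm$ consisting of discrete and faithful representations, with the following properties.
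\begin{enumerate}
\item[(a)] The quotient $\cT^+/\PGL_n(\RR)$ is a cell of dimension $(2h-2+k)(n^2-1)+k(n-1)$. A generic representation in it is Zariski dense. For $n\ge4$, none is positive.
\item[(b)] Every representation in $\cT^-$ is Zariski dense in $\SO(g,g+1)$. For $g\ge3$, none is positive.
\end{enumerate}
\end{theorem}

\begin{proof}
For a given $j$, let $A$ and $S$ be matrices representing $\rho(d_j)$ and $\rho(s_j)$.
In the case of $\Gamma^-$, take them in $\SO(g,g+1)$.
Put $B=SA^{\pm1}S^{-1}$, and let $\ell_j$ be the axis of $d_j$.
We define $\cT^\pm$ by three conditions:
\begin{enumerate}
\item[(i)] the restriction of $\rho$ to $\pi_1\Sigma$ is Hitchin;
\item[(ii)] for each $j$, the matrix $A+B$ has rank one;
\item[(iii)] for each $j$, we have $\sigma_A=\sigma(\tilde\Sigma,\ell_j)^*$.
\end{enumerate}
Under (i) and (ii), with $A$ normalized as usual, $(A,B)$ is a hypergeometric pair, so (iii) makes sense.
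For $\Gamma^-$ this uses that $A$ and $A^{-1}$ have the same spectrum.

\medskip\noindent\emph{Discreteness and faithfulness.}
We first check that $S$ exchanges $\sigma_A$ and $\sigma_B$.
For $\Gamma^+$ this is clear, since $S$ conjugates $(A,B)$ to $(B,A)$.
For $\Gamma^-$, it conjugates $(A,B)$ to $(B^{-1},A^{-1})$.
The image of
\[
A^{-1}+B^{-1}=A^{-1}(A+B)B^{-1}=B^{-1}(A+B)A^{-1}
\]
is $[A^{-1}v]=[B^{-1}v]$, and this point lies in both $\sigma_A$ and $\sigma_B$.
So the inverse pair has the same two simplices, and the claim follows.

Thus \eqref{eq:assign} is equivariant under $\langle d_j,s_j\rangle$.
Take as walls all translates of the $\ell_j$.
Condition (1) of Lemma~\ref{lem:criterion} holds by Proposition~\ref{prop:table} and Lemma~\ref{lem:hitchin}, and condition (2) is (iii).
So $\rho$ is discrete and faithful.

\medskip\noindent\emph{Openness.}
The matrix $AB^{-1}$ has determinant one and represents $\rho(\tau_j)$.
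On $\cX^\pm$ it is an involution or the identity for odd $n$, and plus or minus a transvection for even $n$.
Its trace is locally constant and decides whether (ii) holds.
So (ii) is an open and closed condition.
Condition (i) is open.
Where (i) and (ii) hold, both simplices in (iii) vary continuously, so (iii) is open and closed there.

\medskip\noindent\emph{Closedness.}
By the previous step, it suffices to prove that $\rho(d_j)$ stays loxodromic in a limit of representations in $\cT^\pm$.
Fix $\gamma\in\pi_1\Sigma\setminus\langle d_j\rangle$.
For $\rho\in\cT^\pm$, normalize all matrices to have determinant $\pm1$, and write them in the basis $(e_i)$ of Lemma~\ref{lem:cauchy}.
As before, $E$ is the diagonal matrix of alternating signs.

By (iii) and Lemma~\ref{lem:hitchin}, $\rho(\gamma)\sigma_A\subset\sigma_A^*$.
So $E\rho(\gamma)=\pm W$ with $W$ nonnegative.
Also $S\sigma_A^*=\sigma_B^*$, which is spanned by the columns of $\Phi$.
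So $SE=\pm\Phi D$, where $D$ is a nonnegative monomial matrix.
Thus $E\rho(\gamma s_j)E=\pm W\Phi D$, and in particular $|\det(DW)|=1/\det\Phi$.

The entries of $\Phi$ are at least $1/2r_1$.
The entries of the nonnegative matrix $DW$ add up to at least $|\det(DW)|^{1/n}$.
With \eqref{eq:cauchy} we obtain the collar inequality
\[
|\tr\rho(\gamma s_j)|=\tr(DW\Phi)\ \ge\ \frac{(\det\Phi)^{-1/n}}{2r_1}\ =\ \frac1{r_1}\prod_{i<l}\Bigl(\frac{r_i+r_l}{r_i-r_l}\Bigr)^{2/n}.
\]
Along a convergent sequence, the left side and $r_1$ are bounded, and $r_n$ is bounded away from zero.
So no two eigenvalues collide, and the limit of $\rho(d_j)$ is loxodromic.

\medskip\noindent\emph{Proof of (a).}
Fix a Hitchin representation and, for each $j$, a point $[v_j]\in\sigma(\tilde\Sigma,\ell_j)^*$.
By Lemma~\ref{lem:cauchy} this point determines $B$.
By the same lemma, exactly one $S\in\PGL_n(\RR)$ conjugates $(A,B)$ to $(B,A)$, and $S^2$ is scalar.
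Hence these data parametrize $\cT^+$, continuously in both directions.

Choose an endpoint of a boundary lift other than $\ell_j$.
Its line, with alternate signs changed, is a base point in $\sigma(\tilde\Sigma,\ell_j)^*$.
Comparing $[v_j]$ with it gives $n-1$ positive coordinates that are invariant under conjugation.
So the quotient is the product of the Hitchin cell with $\RR^{k(n-1)}$.

For $n\ge3$, the spectrum of $\rho(d_1)$ is generically not invariant under inversion.
Lemma~\ref{lem:zariski} gives the density, and Lemma~\ref{lem:notpositive} gives the last claim.

\medskip\noindent\emph{Proof of (b).}
The same two lemmas apply, and it remains to show that $\cT^-$ is nonempty.
Start with the $2g$-th symmetric power of a Fuchsian representation of $\pi_1\Sigma$, and let $q$ be its invariant form.
In the monomial eigenbasis of $\rho(d_j)$, the form $q$ is antidiagonal with alternating signs.
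The simplex $\sigma(\tilde\Sigma,\ell_j)$ contains the $2g$-th power of a linear form, so it is the simplex spanned by this basis or its opposite.
As $n$ is odd, $q$ is therefore antidiagonal with alternating signs in any ordered eigenbasis spanning $\sigma(\tilde\Sigma,\ell_j)^*$.

Take a hypergeometric pair $(A,B)$ with the spectrum of $\rho(d_j)$.
Its contragredient is a hypergeometric pair with the same spectrum.
So by Lemma~\ref{lem:cauchy} the pair preserves a nondegenerate form $q'$, unique up to scale, and $q'$ is symmetric because $n$ is odd.
The reflection $T=T^{-1}=I-v\phi A^{-1}$ preserves $q'$, so $q'(v,\cdot)$ is proportional to $\phi A^{-1}$.
Hence the numbers
\[
q'(e_{n+1-i},e_i)=q'(v,e_i)
\]
are proportional to $c_i/r_i$, and they alternate in sign.
After rescaling the $e_i$ by positive factors, $q'$ has the same matrix as $\pm q$.
We can thus conjugate the pair so that $A=\rho(d_j)$, $\sigma_A=\sigma(\tilde\Sigma,\ell_j)^*$ and $B\in\SO(q)$.

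By Lemma~\ref{lem:cauchy}, some $S\in\SL_n(\RR)$ conjugates $(A,B)$ to $(B^{-1},A^{-1})$.
Then $S^2$ is scalar, and $S$ multiplies $q$ by a scalar.
Both scalars are real $n$-th roots of unity, so both equal one.
Finally, $(AS)^2=AB^{-1}=-T$ has order two.
Setting $\rho(s_j)=S$ for each $j$ gives a point of $\cT^-$.
\end{proof}

We do not know whether the analogous statement holds for every orientable orbifold of positive genus whose cone points have order two and are sent to reflections.
Such an orbifold leads to pairs $A,B$ with different spectra, and for these the analogue of Proposition~\ref{prop:table} can fail.

\section{The new components contain thin groups}

\begin{theorem}\label{thm:thin}
For every $n\ge3$, the set $\cT_n$ contains a pair of integer matrices that generates a Zariski dense subgroup of infinite index in $\SL_n(\ZZ)$.
\end{theorem}

\begin{proof}
Define
\[
p_0=1,\qquad p_1=x-1,\qquad p_{i+1}=(x-2)p_i-p_{i-1}.
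\]
Then $p_n$ is the characteristic polynomial of the Jacobi matrix $LL^t$, where $L$ has ones on and just below the diagonal and zeros elsewhere.
Its roots $r_i$ are therefore positive and simple, with product one.
They interlace those of $p_{n-1}$, so $p_{n-1}(r_i)p_n'(r_i)>0$.
The recurrence also shows that $p_{n-1}$ is a unit in the ring $\ZZ[x]/(p_n)$.

Identify this ring with the integer polynomials of degree less than $n$.
Let $a$ be multiplication by $x$, let $b_0$ be the substitution $x\mapsto-x$, and put
\[
b=(-1)^{n+1}\,b_0\,p_{n-1}(a)\in\GL_n(\ZZ).
\]
The Lagrange polynomials $p_n(x)/\bigl((x-r_j)p_n'(r_j)\bigr)$ form an eigenbasis of $a$.
Evaluating at the $r_i$ shows that, in this basis,
\[
b_{ij}=(-1)^np_n(-r_i)\cdot\frac1{r_i+r_j}\cdot\frac{p_{n-1}(r_j)}{p_n'(r_j)} .
\]
The outer factors are positive, so a diagonal conjugation brings the pair to the form \eqref{eq:normal}.
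In particular $\det b=1$ and $(a,b)\in\cT_n$.

We have $\tr a=\tr LL^t=2n-1$ and $\tr a^{-1}=n(n+1)/2$, and these differ for $n\ge3$.
So the group is Zariski dense by Lemma~\ref{lem:zariski}.
By Theorem~\ref{thm:torus} it is free or cocompact Fuchsian, so it does not have property (T).
Its index in $\SL_n(\ZZ)$ is therefore infinite.
\end{proof}

For example, when $n=3$ the construction gives
\[
a=\begin{pmatrix}0&0&1\\1&0&-6\\0&1&5\end{pmatrix},\qquad
b=\begin{pmatrix}1&1&2\\3&5&11\\1&2&5\end{pmatrix},\qquad
ab+ba=\begin{pmatrix}2&4&10\\0&0&0\\10&20&50\end{pmatrix}.
\]
For odd $n\ge5$ it gives thin cocompact Fuchsian subgroups of $\SL_n(\ZZ)$ that are not Hitchin.
They remain discrete and faithful under every deformation in $\SL_n(\RR)$, however large.

\begin{thebibliography}{BCGGO}

\bibitem[ALS]{ALS} D.~Alessandrini, G.-S.~Lee and F.~Schaffhauser, \emph{Hitchin components for orbifolds}, J. Eur. Math. Soc. 25 (2023).

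\bibitem[BCGGO]{BCGGO} S.~Bradlow, B.~Collier, O.~Garc\'ia-Prada, P.~Gothen and A.~Oliveira, \emph{A general Cayley correspondence and higher rank Teichm\"uller spaces}, Ann. of Math. 200 (2024).

\bibitem[BDN]{BDN} J.~Bajpai, D.~Dona and M.~Nitsche, \emph{Thin monodromy in $\Sp(4)$ and $\Sp(6)$}, 2025.

\bibitem[BGLPW]{BGLPW} J.~Beyrer, O.~Guichard, F.~Labourie, B.~Pozzetti and A.~Wienhard, \emph{Positivity, cross-ratios and the collar lemma}, preprint, 2024.

\bibitem[BH]{BH} F.~Beukers and G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).

\bibitem[Bir]{Bir} G.~Birkhoff, \emph{Extensions of Jentzsch's theorem}, Trans. Amer. Math. Soc. 85 (1957).

\bibitem[BIW]{BIW} M.~Burger, A.~Iozzi and A.~Wienhard, \emph{Surface group representations with maximal Toledo invariant}, Ann. of Math. 172 (2010).

\bibitem[Bro]{Bro} M.~S.~Brodski\u{\i}, \emph{Triangular and Jordan representations of linear operators}, Amer. Math. Soc., 1971.

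\bibitem[BT]{BT} C.~Brav and H.~Thomas, \emph{Thin monodromy in $\Sp(4)$}, Compos. Math. 150 (2014).

\bibitem[CG]{CG} S.~Choi and W.~Goldman, \emph{The deformation spaces of convex $\mathbb{RP}^2$-structures on 2-orbifolds}, Amer. J. Math. 127 (2005).

\bibitem[FF]{FF} S.~Filip and C.~Fougeron, \emph{A cyclotomic family of thin hypergeometric monodromy groups in $\Sp_4(\RR)$}, Geom. Dedicata 218 (2024).

\bibitem[FG]{FG} V.~Fock and A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem[Fil]{Fil} S.~Filip, \emph{Uniformization of some weight 3 variations of Hodge structure, Anosov representations, and Lyapunov exponents}, arXiv:2110.07533.

\bibitem[FR]{FR} V.~Fock and A.~Rosly, \emph{Poisson structure on moduli of flat connections on Riemann surfaces and the $r$-matrix}, Amer. Math. Soc. Transl. Ser. 2, 191 (1999).

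\bibitem[GLW]{GLW} O.~Guichard, F.~Labourie and A.~Wienhard, \emph{Positivity and representations of surface groups}, arXiv:2106.14584.

\bibitem[GW12]{GW12} O.~Guichard and A.~Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).

\bibitem[GW25]{GW} O.~Guichard and A.~Wienhard, \emph{Generalizing Lusztig's total positivity}, Invent. Math. 239 (2025).

\bibitem[Hit]{Hit} N.~Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992).

\bibitem[KP]{KP} F.~Kassel and R.~Potrie, \emph{Eigenvalue gaps for hyperbolic groups and semigroups}, J. Mod. Dyn. 18 (2022).

\bibitem[Lab]{Lab} F.~Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

\bibitem[LLS]{LLS} G.-S.~Lee, J.~Lee and F.~Stecker, \emph{Anosov triangle reflection groups in $\SL(3,\RR)$}, preprint, 2021.

\bibitem[LM]{LM} F.~Labourie and G.~McShane, \emph{Cross ratios and identities for higher Teichm\"uller--Thurston theory}, Duke Math. J. 149 (2009).

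\bibitem[Lus]{Lus} G.~Lusztig, \emph{Total positivity in reductive groups}, in Lie theory and geometry, Progr. Math. 123, 1994.

\bibitem[LZ]{LZ} G.-S.~Lee and T.~Zhang, \emph{Collar lemma for Hitchin representations}, Geom. Topol. 21 (2017).

\bibitem[RS]{RS} S.~Ruijsenaars and H.~Schneider, \emph{A new class of integrable systems and its relation to solitons}, Ann. Physics 170 (1986).

\bibitem[RTTW]{RTTW} J.~M.~Riestenberg, D.~Taha, S.~Trettel and A.~Wienhard, \emph{Resolving thinness of degree-six symplectic hypergeometric monodromy groups}, arXiv:2605.25935.

\bibitem[Sar]{Sar} P.~Sarnak, \emph{Notes on thin matrix groups}, in Thin groups and superstrong approximation, MSRI Publ. 61, 2014.

\bibitem[Wie]{Wie} A.~Wienhard, \emph{An invitation to higher Teichm\"uller theory}, Proceedings of the ICM, Rio de Janeiro, 2018.

\end{thebibliography}

\end{document}
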